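\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Cov}{Cov}

\title{One Infinite Cluster, One Random-Cluster Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The free and wired random-cluster measures differ whenever the free measure has more than one infinite cluster. We prove the converse for cluster weights $1<q\leq 2$ on every locally finite graph, provided that the free measure percolates with uniformly positive density at some smaller edge parameter. No symmetry, amenability or planarity is assumed. On any quasi-transitive graph and at any supercritical parameter, it follows that equality of the two measures, uniqueness of the free infinite cluster and long-range order are equivalent, and that they persist as the parameter increases. Away from the critical point, the two measures on a transitive graph thus differ exactly in the non-uniqueness phase, which is an interval. An example shows that uniqueness of the wired infinite cluster is not sufficient.
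\end{abstract}

\maketitle

\section{Introduction}
The random-cluster model on an infinite graph has two distinguished Gibbs measures, the free and the wired, and all others lie between them. The wired measure counts all infinite clusters as one, while the free measure keeps them apart. So if the free measure has several infinite clusters, the two measures are different. Whether this is the only obstruction in the supercritical phase is an old problem. On $\Z^d$, it is the question of uniqueness of the random-cluster measure above the critical point \cite{Gri04}. For the Ising model, it asks when the free state is the average of the $+$ and $-$ states. On non-amenable graphs, where several infinite clusters can coexist, it decides whether the uniqueness threshold of Häggström, Jonasson and Lyons \cite{HJL} is the last point at which boundary conditions matter.

Let $\G=(V,E)$ be infinite, connected and locally finite, and fix $q\in(1,2]$. For a finite set $F\subset E$, parameters $\bp=(p_e)\in[0,1]^E$ and a set $T\subset V$, define the random-cluster measure on $\{0,1\}^F$ with $T$ wired by
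$$
\phi^T_{F,\bp}[\omega]\propto q^{k_T(\omega)}\prod_{e\in F}p_e^{\omega(e)}(1-p_e)^{1-\omega(e)}.
$$
Here $k_T(\omega)$ is the number of open clusters in the graph spanned by $F$ which do not meet $T$. Edges outside $F$ are regarded as closed, and we omit $T$ when it is empty. Let $\Lambda_n$ be the ball of radius $n$ around a fixed vertex, $E_n$ the set of edges with both endpoints in $\Lambda_n$, and $\partial\Lambda_n$ the set of vertices of $\Lambda_n$ with a neighbour outside it. The free and wired measures are
$$
\phi^0_{\bp}=\lim_{F\nearrow E}\phi_{F,\bp}\qquad\text{and}\qquad \phi^1_{\bp}=\lim_{n\to\infty}\phi^{\partial\Lambda_n}_{E_n,\bp}.
$$
We write $p$ in place of $\bp$ when all parameters equal $p$. Finally, let
$$
\lambda(p)=\inf_{F\text{ finite}}\ \liminf_{x,y\to\infty}\ \phi^0_p[x\cc y\mid F\text{ is closed}],
$$
where $x\to\infty$ means that $x$ leaves every finite set. This measures the long-range order which survives the removal of any finite set of edges.

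\begin{theorem}\label{thm:main}
Let $\G$ be infinite, connected and locally finite, let $1<q\leq2$ and let $0<r<p<1$. Suppose that $\inf_{x}\phi^0_r[x\cc\infty]>0$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $\phi^0_p=\phi^1_p$;
\item[(ii)] $\phi^0_p$ almost surely has exactly one infinite cluster;
\item[(iii)] $\lambda(p)>0$.
\end{enumerate}
If they hold, then $\phi^0_{\bp}=\phi^1_{\bp}$ for every $\bp\in[p,1)^E$, and this measure almost surely has exactly one infinite cluster.
\end{theorem}

Let $p_c$ and $p_u$ be the infima of the $p$ for which $\phi^0_p$ almost surely has at least one, respectively exactly one, infinite cluster. On a quasi-transitive graph, the density assumption holds for some $r<p$ precisely when $p>p_c$, and (iii) can be replaced by ordinary long-range order.

\begin{theorem}\label{thm:qt}
Let $\G$ be quasi-transitive, let $1<q\leq 2$ and let $p_c<p<1$. Then \textup{(i)} and \textup{(ii)} are both equivalent to
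$$
\inf_{x,y\in V}\phi^0_p[x\cc y]>0.
$$
In particular, \textup{(i)} and \textup{(ii)} hold for every $p\in(p_u,1)$.
\end{theorem}

\begin{corollary}\label{cor:diagram}
Let $\G$ be transitive, let $1<q\leq2$ and let $p\in(0,1)\setminus\{p_c\}$. Then $\phi^0_p=\phi^1_p$ if and only if $\phi^0_p$ almost surely has at most one infinite cluster. Thus, the two measures agree for $p<p_c$, differ for $p_c<p<p_u$, and agree for $p>p_u$.
\end{corollary}

For $q=2$, the Edwards--Sokal coupling turns Theorem~\ref{thm:qt} into a statement about spins: for $p>p_c$, the free Ising state is the average of the $+$ and $-$ states if and only if its two-point function is bounded away from zero.

It matters that (ii) concerns the free measure. Let $\T_d$ be the $d$-regular tree.

\begin{proposition}\label{prop:example}
Let $1<a<q\leq 2$ and $p=a/\sqrt d$. For $d$ large enough, on $\T_d\times\Z$ the measure $\phi^1_p$ almost surely has exactly one infinite cluster, while $\phi^0_p$ almost surely has more than one.
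\end{proposition}

\subsection{Prior work. Boundary conditions and the number of infinite clusters}
On amenable quasi-transitive graphs, there is at most one infinite cluster \cite{BK}, and convexity of the pressure gives $\phi^0_p=\phi^1_p$ for all but countably many $p$ \cite{Gri06,Jon}. For $q=2$, exceptional values were ruled out by Bodineau \cite{Bod} on $\Z^d$ above $p_c$, and by Raoufi \cite{Rao} on all amenable transitive graphs, including at $p_c$. For $1<q<2$, Wu and Yang \cite{WY} recently proved that the wired measure on $\Z^d$, $d\geq3$, does not percolate at $p_c$. Together with Corollary~\ref{cor:diagram}, this gives uniqueness of the measure on these lattices for every $p$.

Without amenability, the convexity argument is lost, and the two measures can differ on a whole interval \cite{Jon,HJL}. In the planar case, duality turns the uniqueness phase into a subcritical phase, see Wu \cite{Wu}, Häggström, Jonasson and Lyons \cite{HJL} and Hutchcroft \cite{Hut23}. We know of no earlier result which gives $\phi^0_p=\phi^1_p$ for all $p>p_u$ on general non-amenable transitive graphs, for any $q>1$.

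For Bernoulli percolation, monotonicity of uniqueness is due to Häggström and Peres \cite{HP} and Schonmann \cite{Sch}. Symmetry was replaced by a uniform percolation assumption in \cite{HPS}. Lyons and Schramm \cite{LS} showed that long-range order implies uniqueness for insertion-tolerant ergodic percolations on unimodular transitive graphs, and Tang \cite{Tang} removed unimodularity in the Bernoulli case. For the random-cluster model, monotonicity of uniqueness on unimodular graphs is \cite[Proposition 5.2]{Lyo}. Häggström, Jonasson and Lyons \cite[Section 3]{HJL} expected it on all quasi-transitive graphs, and Theorem~\ref{thm:qt} confirms this for the free measure with $1<q\leq2$.

\subsection{Proof idea}
Let $m(o,T)$ be the probability that $o$ is connected to $T$ when $T$ is wired. For $q\leq2$, this is a submodular function of $T$. Consequently, a random subset of $\partial\Lambda_n$ which contains each vertex with probability at least $c$ has at least a fraction $c$ of the effect of wiring all of $\partial \Lambda_n$. This holds however strongly its points are correlated.

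The random subset will be the trace on $\partial\Lambda_n$ of the cluster of one distant vertex $z$. An explored cluster is surrounded by closed edges, so we explore it at slightly lowered parameters and reopen some of these edges by sprinkling. The outcome is that adding $z$ to $T$ closes a fixed fraction of the gap between $m(o,T)$ and the wired percolation probability. A bounded number of distant vertices therefore closes almost all of it. But if the free infinite cluster is unique, then wiring a bounded number of distant vertices has no effect near $o$. So the free and wired percolation probabilities agree.

For $q=2$, submodularity follows from the inequality of Griffiths, Hurst and Sherman \cite{GHS}, whose use for uniqueness of Gibbs measures goes back to Preston \cite{Pre}. We prove the extension to $1<q\leq2$ that we need. Sprinkling on the boundary of a cluster is also the mechanism of \cite{HP,Sch}, and the sequential coupling we use for it is standard (see, e.g., \cite{Sev}).

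\section{Proof of the main results}

\subsection{Preliminaries}
We use the basic properties of the model from \cite[Chapters 3 and 4]{Gri06}: the FKG inequality, the domain Markov property, finite energy, and the fact that $\phi^T_{F,\bp}$ is stochastically increasing in $F$, $\bp$ and $T$. Conditioning on the states of finitely many edges amounts to setting their parameters to $0$ or $1$. Given all other edges, $e$ is open with probability $p_e$ if its endpoints are joined off $e$ (the wiring included), and otherwise with probability
$$
\pi(p_e)=\frac{p_e}{p_e+q(1-p_e)}.
$$
The same rule holds for $\phi^0_p$. It holds for $\phi^1_p$ if all infinite clusters are regarded as joined \cite[Section 2.3]{HJL}.

Define $m_{F,\bp}(o,T)=\phi^T_{F,\bp}[o\cc T]$. This is increasing in $F$, $\bp$ and $T$, and $m_{F,\bp}(o,\{z\})=\phi_{F,\bp}[o\cc z]$. For finite $T$, let $N_T$ be the number of clusters meeting $T$. The density of $\phi^T_{F,\bp}$ with respect to $\phi_{F,\bp}$ is proportional to $q^{-N_T}$. Coupling the measures $\phi_{E_n,\bp}$ increasingly in $n$, we get
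\begin{equation}\label{eq:density}
m_{\bp}(o,T):=\lim_{F\nearrow E}m_{F,\bp}(o,T)=\frac{\phi^0_{\bp}[q^{-N_T}\mathbf 1_{o\cc T}]}{\phi^0_{\bp}[q^{-N_T}]}.
\end{equation}
We also set
$$
\theta^0_{\bp}(o)=\phi^0_{\bp}[o\cc\infty]\qquad\text{and}\qquad\theta^1_{\bp}(o)=\lim_{n\to\infty}m_{E_n,\bp}(o,\partial\Lambda_n).
$$
By comparison of boundary conditions, the last sequence is decreasing once $o\in\Lambda_n$, and $\theta^0_{\bp}(o)\leq\phi^1_{\bp}[o\cc\infty]\leq\theta^1_{\bp}(o)$.

The first lemma is the reason for the restriction to $q\leq2$.

\begin{lemma}[Submodularity]\label{lem:submodular}
For $T\subset T'$ and any vertices $o$ and $x$,
$$
m_{F,\bp}(o,T'\cup\{x\})-m_{F,\bp}(o,T')\leq m_{F,\bp}(o,T\cup\{x\})-m_{F,\bp}(o,T).
$$
\end{lemma}
\begin{proof}
We use the colouring of the fuzzy Potts model \cite{Hag}. Sample $\omega\sim\phi^T_{F,\bp}$, colour the clusters meeting $T$ red, and colour every other cluster red independently with probability $1/q$. Let $a_x$ be the indicator that $x$ is red, and let $\mu^T_F$ be the law of $(a_x)$. By comparing weights,
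$$
\mu^{T\cup\{v\}}_F=\mu^T_F[\;\cdot\mid a_v=1]\qquad\text{and}\qquad \mu^T_F[a_x]=\tfrac1q+\big(1-\tfrac1q\big)m_{F,\bp}(x,T).
$$
Write $\bar a_x=a_x-\mu^T_F[a_x]$, $C^T_F(x,y)=\mu^T_F[\bar a_x\bar a_y]$ and $U^T_F(x,y,z)=\mu^T_F[\bar a_x\bar a_y\bar a_z]$. For a fixed vertex $v$, conditioning on $a_v=1$ gives
\begin{align}
\delta_x:=\mu^{T\cup\{v\}}_F[a_x]-\mu^T_F[a_x]&=\frac{C^T_F(x,v)}{\mu^T_F[a_v]},\label{eq:mean}\\
C^{T\cup\{v\}}_F(x,y)-C^T_F(x,y)&=\frac{U^T_F(x,y,v)}{\mu^T_F[a_v]}-\delta_x\delta_y.\label{eq:cov}
\end{align}
Since $m_{F,\bp}$ increases with $T$, we have $\delta_x\geq0$, and hence $C^T_F\geq0$.

We claim that $U^T_F\leq0$ for all $T$, and prove it by induction on $|F|$. Suppose first that no edge of $F$ joins $T$ to its complement. If one of $x,y,z$ lies in $T$, then $U^T_F(x,y,z)=0$. Otherwise, each of the three vertices is red with probability $1/q$ given $\omega$, and so
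$$
U^T_F(x,y,z)=\tfrac1q\big(1-\tfrac1q\big)\big(1-\tfrac2q\big)\,\phi^T_{F,\bp}[x\cc y\cc z]\leq0 .
$$

Suppose next that $e\in F$ joins $T$ to $v\notin T$. Let $F'=F\setminus\{e\}$ and $t=\phi^T_{F,\bp}[e\text{ is open}]$. Conditioning on the state of $e$ gives $\mu^T_F=(1-t)\mu^T_{F'}+t\mu^{T\cup\{v\}}_{F'}$. Define $\delta$ by \eqref{eq:mean} on $F'$, and put $D=C^{T\cup\{v\}}_{F'}-C^T_{F'}$. Expanding the third central moment of the mixture,
\begin{align*}
U^T_F(x,y,z)={}&(1-t)\,U^T_{F'}(x,y,z)+t\,U^{T\cup\{v\}}_{F'}(x,y,z)\\
&+t(1-t)\big(\delta_xD(y,z)+\delta_yD(x,z)+\delta_zD(x,y)+(1-2t)\delta_x\delta_y\delta_z\big).
\end{align*}
The first line is non-positive by the induction hypothesis. The induction hypothesis and \eqref{eq:cov} also give $D(y,z)\leq-\delta_y\delta_z$, and likewise for the other two pairs. The bracket is therefore at most $-(2+2t)\delta_x\delta_y\delta_z\leq0$, which proves the claim.

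By the claim and \eqref{eq:cov}, $C^T_F(o,x)$ is non-negative and decreasing in $T$, while $\mu^T_F[a_x]$ is increasing in $T$. By \eqref{eq:mean}, their ratio is $(1-\frac1q)\big(m_{F,\bp}(o,T\cup\{x\})-m_{F,\bp}(o,T)\big)$.
\end{proof}

In particular, $m_{F,\bp}(o,T)\leq\sum_{x\in T}\phi_{F,\bp}[o\cc x]$. We will mostly use the following standard consequence of submodularity.

\begin{lemma}\label{lem:fraction}
Let $X$ be a finite set of vertices and $\xi$ a random subset which contains each $x\in X$ with probability at least $c$. Then
$$
\Ex[m_{F,\bp}(o,T\cup\xi)]\geq(1-c)\,m_{F,\bp}(o,T)+c\,m_{F,\bp}(o,T\cup X).
$$
\end{lemma}
\begin{proof}
Put $f(A)=m_{F,\bp}(o,T\cup A)$, enumerate $X=\{x_1,\dots,x_n\}$ and let $X_i=\{x_1,\dots,x_i\}$. By Lemma~\ref{lem:submodular},
$$
f(\xi)-f(\emptyset)=\sum_{i=1}^n\big(f(\xi\cap X_i)-f(\xi\cap X_{i-1})\big)\geq\sum_{i=1}^n\mathbf 1_{x_i\in\xi}\big(f(X_i)-f(X_{i-1})\big).
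$$
The increments on the right are non-negative, so taking expectations finishes the proof.
\end{proof}

The measure $\phi^0_{\bp}$ is tail-trivial on every graph\footnote{The argument allows arbitrary parameters. If $A$ is an increasing event depending on edges in $F$ and $B$ is a tail event, then $\phi^0_{\bp}[A\cap B]\geq\phi_{F,\bp}[A]\phi^0_{\bp}[B]$. Let $F\nearrow E$ and apply the same bound to $B^c$.} \cite{Lyo}, and so $\phi^0_p$ is ergodic when $\G$ is quasi-transitive. Call a sequence of functions $f_i:\{0,1\}^E\to[0,1]$ \emph{remote} if for every finite $F$ there are functions $g_i$ of the edges outside $F$, with values in $[0,1]$, such that $\phi^0_{\bp}[|f_i-g_i|]\to0$. For a remote sequence and any event $A$,
\begin{equation}\label{eq:remote}
\Cov_{\phi^0_{\bp}}(f_i,\mathbf 1_A)\longrightarrow0.
\end{equation}
Indeed, the absolute value of the covariance is at most $\|f_i-g_i\|_1+\|\phi^0_{\bp}[A\mid\omega_{E\setminus F}]-\phi^0_{\bp}[A]\|_1$. The second term tends to zero as $F\nearrow E$, by tail-triviality and backwards martingale convergence.

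\begin{lemma}\label{lem:far}
Let $\bp\in[0,1]^E$.
\begin{enumerate}
\item[(a)] For every event $A$ of positive probability, $\phi^0_{\bp}[x\cc\infty\mid A]-\theta^0_{\bp}(x)\to0$ as $x\to\infty$.
\item[(b)] Suppose that for every finite $F$, the configuration $\omega\setminus F$ has at most one infinite cluster $\phi^0_{\bp}$-almost surely. If the sets $T_i$ have bounded size and their distance to $o$ tends to infinity, then $\limsup_i m_{\bp}(o,T_i)\leq\theta^0_{\bp}(o)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W_F$ be the union of the finite clusters of $\omega\setminus F$ which contain an endpoint of an edge of $F$. This is a finite set. A vertex $x\notin W_F$ is connected to infinity in $\omega$ if and only if it is in $\omega\setminus F$. Hence, $\mathbf 1_{x\cc\infty}$ is remote as $x\to\infty$, and (a) follows from \eqref{eq:remote}.

In the setting of (b), $N_{T_i}(\omega)=N_{T_i}(\omega\setminus F)$ whenever $T_i$ avoids $W_F$, so $q^{-N_{T_i}}$ is remote. The probability that the cluster of $o$ is finite and meets $T_i$ tends to zero. By \eqref{eq:remote}, the numerator in \eqref{eq:density} is thus at most $\theta^0_{\bp}(o)\phi^0_{\bp}[q^{-N_{T_i}}]$ plus a term tending to zero. The denominator is at least $q^{-|T_i|}$, which is bounded away from zero.
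\end{proof}

\subsection{The main proof}
The next lemma says that wiring a single vertex yields a fixed fraction of the effect of wiring its entire cluster, provided that this cluster is sampled at lower parameters.

\begin{lemma}[Sprinkling]\label{lem:sprinkling}
Let $F_0\subset F_1\subset F$ be finite edge sets, let $\varepsilon\in(0,\frac12]$ and let $\br\leq\bp$. Suppose that $r_e=0$ on $F_0$ and that $p_e-r_e\geq2\varepsilon$ on $F_1\setminus F_0$. Let $\mathcal C$ be the cluster of a vertex $z$ under $\phi_{F,\br}$. Then, for all $o$ and $T$,
$$
m_{F,\bp}(o,T\cup\{z\})\geq(1-\varepsilon)\,m_{F_0,\bp}(o,T)+\varepsilon\,\Ex[m_{F_1,\bp}(o,T\cup\mathcal C)].
$$
\end{lemma}
\begin{proof}
We sample $\omega'\sim\phi_{F,\br}$ and $\omega\sim\phi^{T\cup\{z\}}_{F,\bp}$ one edge at a time from independent uniform variables $Y_e\in[0,1]$. Fix an order on the edges. At each step, take the first unrevealed $e\in F\setminus F_0$ with an endpoint already known to be connected to $z$ in $\omega'$. Let $\alpha_e$ be the $\phi_{F,\br}$-probability that $e$ is open given the revealed part of $\omega'$. Let $\beta_e$ be the $\phi^{T\cup\{z\}}_{F,\bp}$-probability that it is open given the revealed part of $\omega$. Set
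$$
\omega'(e)=\mathbf 1_{Y_e\leq\alpha_e}\qquad\text{and}\qquad\omega(e)=\mathbf 1_{Y_e\leq\beta_e}.
$$
When no such edge remains, complete both configurations according to their conditional laws.

By induction, $\omega'\leq\omega$ on the revealed edges and $\alpha_e\leq\beta_e$. Moreover, the conditional probability that the endpoints of $e$ are joined off $e$ is at least as large for $\omega$ as for $\omega'$. Since $\pi(t)\leq t$ and $\pi'(t)\geq1/q\geq1/2$, it follows that
\begin{equation}\label{eq:gap}
\beta_e\geq\alpha_e+\varepsilon\qquad\text{for every revealed }e\in F_1\setminus F_0.
\end{equation}

The edges of $F_0$ are closed in $\omega'$, so the exploration finds the whole $\omega'$-cluster $\mathcal C$ of $z$. The set $R$ of revealed edges consists of the edges of $F\setminus F_0$ with an endpoint in $\mathcal C$. Let $B$ be the set of edges of $F_1\setminus F_0$ with exactly one endpoint in $\mathcal C$, and let $X$ be the set of their other endpoints. Let $\xi\subset X$ be the set of outer endpoints of those $e\in B$ for which $Y_e\leq\alpha_e+\varepsilon$.

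By \eqref{eq:gap}, every vertex of $\mathcal C\cup\xi$ is joined to $z$ by revealed edges which are open in $\omega$. By the domain Markov property and monotonicity,
$$
m_{F,\bp}(o,T\cup\{z\})\geq\Ex[m_{F_1\setminus R,\bp}(o,T\cup\mathcal C\cup\xi)].
$$
Now condition only on the revealed part of $\omega'$. It determines $\mathcal C$, $R$, $B$, $X$ and the $\alpha_e$. Each $e\in B$ is closed in $\omega'$, so $Y_e$ is conditionally uniform on $(\alpha_e,1]$. Hence, $\xi$ contains each vertex of $X$ with conditional probability at least $\varepsilon$, and Lemma~\ref{lem:fraction} gives
$$
m_{F,\bp}(o,T\cup\{z\})\geq(1-\varepsilon)\,\Ex[m_{F_1\setminus R,\bp}(o,T\cup\mathcal C)]+\varepsilon\,\Ex[m_{F_1\setminus R,\bp}(o,T\cup\mathcal C\cup X)].
$$
As $F_0\subset F_1\setminus R$, the first expectation is at least $m_{F_0,\bp}(o,T)$. Every edge of $F_1\cap R$ has both endpoints in $\mathcal C\cup X$, and edges inside the wired set have no effect. Therefore,
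$$
m_{F_1\setminus R,\bp}(o,T\cup\mathcal C\cup X)=m_{F_1,\bp}(o,T\cup\mathcal C\cup X)\geq m_{F_1,\bp}(o,T\cup\mathcal C),
$$
which bounds the second expectation.
\end{proof}

Two applications of this lemma give the main estimate. It is important that the constant does not depend on $T$, nor on the parameters in any finite region.

\begin{lemma}[One distant vertex]\label{lem:contraction}
Let $0<r<p<1$, and suppose that $\theta:=\inf_x\theta^0_r(x)>0$ and $\lambda:=\lambda(p)>0$. There is a $\kappa\in(0,1)$ with the following property. If $\bp\in[0,1]^E$ satisfies $p_e\geq p$ for all but finitely many $e$, then for every vertex $o$ and every finite $T$,
$$
\liminf_{z\to\infty}m_{\bp}(o,T\cup\{z\})\geq(1-\kappa)\,m_{\bp}(o,T)+\kappa\,\theta^1_{\bp}(o).
$$
\end{lemma}
\begin{proof}
Set $\varepsilon=(p-r)/4$, $c=\varepsilon\theta\lambda/5$ and $\kappa=\varepsilon c$. Let $F_0$ be any finite edge set containing the edges with $p_e<p$. Let $\br$ equal $0$ on $F_0$ and $r$ elsewhere. By Lemma~\ref{lem:far}(a), we can choose $n$ such that $o\in\Lambda_n$, $F_0\subset E_n$ and
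\begin{equation}\label{eq:arm}
\theta^0_{\br}(x)\geq\theta/2\qquad\text{for all }x\in\partial\Lambda_n.
\end{equation}
Let $\bs$ equal $0$ on $F_0$, $(r+p)/2$ on $E_n\setminus F_0$ and $p$ outside $E_n$. Then $\br\leq\bs\leq\bp$. Since $\phi^0_{\bs}$ dominates $\phi^0_p[\;\cdot\mid E_n\text{ is closed}]$, there is an $N>n$ such that
\begin{equation}\label{eq:order}
\phi^0_{\bs}[w\cc z]\geq\lambda/2\qquad\text{for all }w\in\partial\Lambda_N\text{ and }z\notin\Lambda_N.
\end{equation}
Fix $z\notin\Lambda_N$ and a finite $F\supset E_N$.

First, we show that the cluster of $z$ has positive density on $\partial\Lambda_n$. Let $x\in\partial\Lambda_n$. We have $s_e-r_e\geq2\varepsilon$ on $F\setminus F_0$. Apply Lemma~\ref{lem:sprinkling} to the parameters $\br\leq\bs$, with $F_1=F$ and empty wired set, exploring the cluster $\mathcal C_x$ of $x$. This gives
$$
\phi_{F,\bs}[z\cc x]\geq\varepsilon\,\Ex[m_{F,\bs}(z,\mathcal C_x)]\geq\varepsilon\,\phi_{F,\br}[x\cc\partial\Lambda_N]\min_{w\in\partial\Lambda_N}\phi_{F,\bs}[z\cc w].
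$$
By \eqref{eq:arm} and \eqref{eq:order}, the limit of the right-hand side as $F\nearrow E$ is at least $\varepsilon\theta\lambda/4$. So for $F$ large enough, the cluster $\mathcal C$ of $z$ under $\phi_{F,\bs}$ contains each $x\in\partial\Lambda_n$ with probability at least $c$.

Second, apply Lemma~\ref{lem:sprinkling} to the parameters $\bs\leq\bp$ with $F_1=E_n$, and then Lemma~\ref{lem:fraction} with $\xi=\mathcal C\cap\partial\Lambda_n$:
\begin{align*}
m_{\bp}(o,T\cup\{z\})&\geq(1-\varepsilon)\,m_{F_0,\bp}(o,T)+\varepsilon\,\Ex[m_{E_n,\bp}(o,T\cup\xi)]\\
&\geq(1-\varepsilon)\,m_{F_0,\bp}(o,T)+\varepsilon(1-c)\,m_{E_n,\bp}(o,T)+\varepsilon c\,m_{E_n,\bp}(o,\partial\Lambda_n)\\
&\geq(1-\kappa)\,m_{F_0,\bp}(o,T)+\kappa\,\theta^1_{\bp}(o).
\end{align*}
Let $z\to\infty$ and then $F_0\nearrow E$.
\end{proof}

We can now compare the free and the wired measure.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
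By the density assumption and tail-triviality, $\phi^0_{\bp}$ almost surely has an infinite cluster for every $\bp\in[p,1)^E$.

The implication (i)$\Rightarrow$(ii) is classical \cite[Section 2.3]{HJL}. Suppose that two infinite clusters occur with positive probability. By finite energy, there is an edge $e$ whose endpoints lie in distinct infinite clusters of $\omega\setminus\{e\}$ with positive probability. On this event, $e$ is open with conditional probability $\pi(p)$ under $\phi^0_p$ and $p>\pi(p)$ under $\phi^1_p$. So the measures differ.

For (ii)$\Rightarrow$(iii), note that $\phi^0_p[\;\cdot\mid F\text{ is closed}]$ has a unique infinite cluster and satisfies the FKG inequality. Lemma~\ref{lem:far}(a) then gives $\lambda(p)\geq\inf_x\theta^0_p(x)^2>0$.

Now assume (iii) and fix $\bp\in[p,1)^E$. We prove the last assertion of the theorem, which contains (i). Let $\mathcal P$ be the set of parameters obtained from $\bp$ by setting finitely many coordinates (possibly none) to $0$ or $1$. Lemma~\ref{lem:contraction} applies to all of them with the same $\kappa$.

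\textbf{Uniqueness of the infinite cluster:}
Let $\bp'\in\mathcal P$ and $x,y\in V$. By the FKG inequality and Lemma~\ref{lem:contraction} with $T=\emptyset$,
$$
\phi^0_{\bp'}[x\cc y]\geq\liminf_{z\to\infty}\phi^0_{\bp'}[x\cc z]\,\phi^0_{\bp'}[y\cc z]\geq\kappa^2\,\theta^0_{\bp'}(x)\,\theta^0_{\bp'}(y).
$$
In other words, for every $n$,
$$
\phi^0_{\bp}[x\cc y\mid\omega_{E_n}]\geq\kappa^2\,\phi^0_{\bp}[x\cc\infty\mid\omega_{E_n}]\,\phi^0_{\bp}[y\cc\infty\mid\omega_{E_n}].
$$
By martingale convergence, $\mathbf 1_{x\cc y}\geq\kappa^2\mathbf 1_{x\cc\infty}\mathbf 1_{y\cc\infty}$ almost surely. So $\phi^0_{\bp}$ has a unique infinite cluster. By finite energy, the same holds for $\omega\setminus F$ for every finite $F$. By absolute continuity, Lemma~\ref{lem:far}(b) therefore applies to every $\bp'\in\mathcal P$.

\textbf{Equality of the percolation probabilities:}
Let $\bp'\in\mathcal P$, $o\in V$ and $k\geq1$. Starting from the empty set, apply Lemma~\ref{lem:contraction} $k$ times. For every $i\geq1$, this gives a set $T_i$ of $k$ vertices at distance at least $i$ from $o$ such that
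$$
m_{\bp'}(o,T_i)\geq\big(1-(1-\kappa)^k\big)\theta^1_{\bp'}(o)-1/i.
$$
Letting $i\to\infty$, Lemma~\ref{lem:far}(b) yields $\theta^0_{\bp'}(o)\geq(1-(1-\kappa)^k)\theta^1_{\bp'}(o)$. As $k$ is arbitrary,
\begin{equation}\label{eq:theta}
\theta^0_{\bp'}(o)=\theta^1_{\bp'}(o)\qquad\text{for all }\bp'\in\mathcal P\text{ and }o\in V.
\end{equation}

\textbf{Equality of the measures:}
Fix an edge $e=xy$. Let $\bp^-$ and $\bp^+$ be obtained from $\bp$ by setting $p_e$ to $0$ and to $1$. By \eqref{eq:theta}, the quantity $\Theta(\bp')=\theta^b_{\bp'}(x)+\theta^b_{\bp'}(y)$ does not depend on $b\in\{0,1\}$. Conditioning on the state of $e$ (in finite volume when $b=1$) gives
$$
\Theta(\bp)=\Theta(\bp^-)+\phi^b_{\bp}[e\text{ is open}]\,\big(\Theta(\bp^+)-\Theta(\bp^-)\big),\qquad b\in\{0,1\}.
$$
Under $\phi^0_{\bp^-}$, exactly one of $x$ and $y$ is connected to infinity with positive probability. This follows from finite energy: close all edges at $x$ and $y$, and then open a shortest path from the infinite cluster to $\{x,y\}$. Since $\phi^0_{\bp^+}$ dominates the law of $\omega\cup\{e\}$ under $\phi^0_{\bp^-}$, we get $\Theta(\bp^+)>\Theta(\bp^-)$. Thus, $\phi^0_{\bp}$ and $\phi^1_{\bp}$ have the same edge marginals. They are stochastically ordered, so they are equal.
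\end{proof}

\begin{remark}
The density assumption and condition \textup{(iii)} are preserved when edges are added to the graph. For instance, $\phi^0_{\bp}=\phi^1_{\bp}$ on any locally finite graph containing $\Z^d$ as a spanning subgraph, for any parameters $p_e<1$ with $\inf_ep_e>p_c(\Z^d)$.
\end{remark}

\subsection{Quasi-transitive graphs}
It remains to show that long-range order survives the removal of finitely many edges. As in \cite{LS}, we use long-range order to single out finitely many clusters in an invariant way. We do so by a Hilbert space argument, which does not require unimodularity.

\begin{lemma}\label{lem:lro}
If $\G$ is quasi-transitive, $p\in(0,1)$ and $c:=\inf_{x,y}\phi^0_p[x\cc y]>0$, then $\lambda(p)>0$.
\end{lemma}
\begin{proof}
Consider the Hilbert space of measurable functions $f(\omega,K)$ of a configuration and one of its clusters, with $\|f\|^2=\phi^0_p[\sum_Kf(\omega,K)^2]$. The automorphisms of $\G$ act on it by linear isometries and permute the vectors $f_x=\mathbf 1_{x\in K}$. Since $\langle f_x,f_y\rangle=\phi^0_p[x\cc y]\geq c$, every element of the closed convex hull of $\{f_x\}$ has squared norm at least $c$. This hull has a unique element $f$ of minimal norm, which is non-negative, non-zero and invariant. By ergodicity, $f(\omega,\cdot)\not\equiv0$ almost surely. As $f(\omega,\cdot)$ is square-summable, the clusters maximising it form a finite, non-empty set $\mathcal K(\omega)$, which depends equivariantly on $\omega$.

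Let $A_x$ be the event that the ball of radius $L$ around $x$ meets every cluster in $\mathcal K$. There are finitely many orbits, so we can fix $L$ with $\phi^0_p[A_x]\geq9/10$ for all $x$. Up to null sets, the $A_x$ are translates of finitely many events, each of which can be approximated by local events. Hence, $\mathbf 1_{A_x}$ is remote as $x\to\infty$. By \eqref{eq:remote}, for every finite $F$ and all sufficiently distant $x$ and $y$,
$$
\phi^0_p[A_x\cap A_y\mid F\text{ is closed}]\geq1/2.
$$
On $A_x\cap A_y$, the two balls are connected to each other. Let $M$ bound the number of edges in a ball of radius $L$. Opening both balls and using the FKG inequality gives $\lambda(p)\geq\pi(p)^{2M}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qt}]
Take $r\in(p_c,p)$. By finite energy and quasi-transitivity, $\inf_x\theta^0_r(x)>0$, so Theorem~\ref{thm:main} applies. Uniqueness of the infinite cluster implies long-range order by the FKG inequality, and long-range order implies (iii) by Lemma~\ref{lem:lro}. If $p>p_u$, then uniqueness holds at some smaller parameter. Long-range order holds there too, and hence at $p$ by monotonicity.
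\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diagram}]
Only the case $p<p_c$ remains. On a transitive graph, $\sum_x\phi^0_p[o\cc x]<\infty$ below the free critical point \cite[Theorem 1.5]{Hut20}. By Lemma~\ref{lem:submodular},
$$
\theta^1_p(o)\leq\liminf_{n\to\infty}\sum_{x\in\partial\Lambda_n}\phi^0_p[o\cc x]=0.
$$
(For $q=2$, this is \cite[Proposition 5.1]{Hut23}.) When $\phi^1_p$ has no infinite cluster, it equals $\phi^0_p$ \cite{ACCN}.
\end{proof}

\subsection{Uniqueness for the wired measure is not enough}
In the example, an edge behaves as if it had parameter $\pi(p)\approx p/q$ under the free measure, and parameter $p$ under the wired measure.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Write $b=d-1$ and $\pi=\pi(p)$, so that $\pi\sqrt b\to a/q<1$ as $d\to\infty$. Both measures dominate Bernoulli percolation with parameter $\pi$, and $\pi b\to\infty$. So both percolate for large $d$.

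\textbf{The free measure:}
Let $x\neq y$ be vertices of a finite graph $F$. Split $x$ into one leaf for each incident edge. Wiring these leaves gives back the original model, while without wiring, the pendant edges are independently open with probability $\pi$. So Lemma~\ref{lem:submodular} gives
$$
\phi_{F,p}[x\cc y]\leq\pi\sum_{u\sim x}\phi_{F-x,p}[u\cc y],
$$
where $F-x$ is $F$ without the edges at $x$. Iterating, $\phi^0_p[x\cc y]\leq\sum_\gamma\pi^{|\gamma|}$, where the sum runs over self-avoiding paths from $x$ to $y$.

Fix an end of $\T_d$. Give a tree step weight $\sqrt b$ if it goes towards this end and $1/\sqrt b$ otherwise, and give steps along $\Z$ weight $1$. The product of the weights along any path from $(v,0)$ to $(v,n)$ is $1$. A self-avoiding path in the tree first moves towards the end and then away from it. So those of length $\ell$ from a given vertex have total weight at most $(\ell+1)b^{\ell/2}$. Cutting $\gamma$ at its steps along $\Z$,
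$$
\sum_{n\in\Z}\phi^0_p[(v,0)\cc(v,n)]\leq\sum_{j\geq0}(2\pi)^jK^{j+1},\qquad K=\sum_{\ell\geq0}(\ell+1)(\pi\sqrt b)^\ell .
$$
This is finite for large $d$, since $K$ stays bounded and $\pi\to0$. There is no long-range order, so by the FKG inequality and ergodicity, there is almost surely more than one infinite cluster.

\textbf{The wired measure:}
Fix $x=(v,i)$ and $y=(w,j)$. Let $k=\lceil d^{3/4}\rceil$, and let $\T'\subset\T_d$ be a $(d-k)$-regular subtree containing $v$ and $w$. Each vertex of $\T'\times\Z$ has $k$ branches of $\T_d\setminus\T'$ attached to it in its own layer. Call the vertex \emph{good} if it is connected to infinity inside these branches. The branches of different vertices are disjoint, and $\pi k\to\infty$. So the good vertices dominate a site percolation with parameter $s=s(d)\to1$. Given the edges outside $\T'\times\Z$, the wired rule makes the edges of $\T'\times \Z$ between good vertices independently open with probability $p$. Hence, $\phi^1_p[x\cc y]$ is at least the probability that $x\cc y$ in site-bond percolation on $\T'\times\Z$ with parameters $(s,p)$.

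We bound the latter in the manner of Grimmett and Newman \cite{GN}. As $a>1$, for large $d$ there are $s'<s$ and $p'<p$ with $(d-k-1)(s'p')^2>1$. At parameters $(s',p')$, the sites and bonds of $\T'$ which are open in both of two given layers form a supercritical percolation. In it, $v$ has an infinite cluster with some probability $\rho>0$. On this event, almost surely one of the infinitely many vertical segments joining the two copies of the cluster is open. So $x\cc(v,n)$ with probability at least $\rho$ for each $n\neq i$, and similarly for $y$.

By the Harris inequality, with probability at least $\rho^2$ there are infinitely many $n$ such that $x\cc(v,n)$ and $y\cc(w,n)$. Raising the parameters to $(s,p)$ almost surely opens the geodesic from $(v,n)$ to $(w,n)$ for one of these $n$. Thus, $\phi^1_p[x\cc y]\geq\rho^2$ for all $x$ and $y$. An ergodic, insertion-tolerant percolation on a unimodular transitive graph whose connection probabilities are bounded away from zero has a unique infinite cluster \cite[Theorem 4.1]{LS}. This applies to $\phi^1_p$, which is ergodic \cite{Lyo}.
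\end{proof}

\section{Open problems}
The smaller parameter $r$ in Theorem~\ref{thm:main} provides the room for sprinkling, and it is the reason that our results leave out $p=p_c$. Raoufi's theorem \cite{Rao} shows that it is not needed for $q=2$ on amenable transitive graphs.

\begin{question}
Does Theorem~\ref{thm:main} remain true with $r=p$?
\end{question}

Lemma~\ref{lem:submodular} fails for every $q>2$. On the path with vertices $x,o,y$, one finds $m(o,\{x,y\})=2\pi+(q-2)\pi^2+O(\pi^3)$, whereas $m(o,\{x\})=m(o,\{y\})=\pi$.

\begin{question}
For $q>2$, which quasi-transitive graphs satisfy $\phi^0_p=\phi^1_p$ for all $p>p_u$?
\end{question}

In Proposition~\ref{prop:example}, the free and wired measures have different numbers of infinite clusters, although $q\leq2$ and the parameter is supercritical.

\begin{question}
For $1<q\leq2$, on which transitive graphs do the free and wired uniqueness thresholds coincide?
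\end{question}

\end{document}
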